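# The optimal arithmetic condition for two commuting holomorphic germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1,\alpha_1,\alpha_2$ be linearly independent over $\mathbb Q$, and let $q_n$ be the denominators of the best simultaneous approximations of $(\alpha_1,\alpha_2)$. We prove that every pair of commuting germs $f_j(z)=e^{2\pi i\alpha_j}z+O(z^2)$ is linearizable if and only if
$$\sum_n \frac{\log\log q_{n+1}}{q_n}<+\infty .$$
The condition remains sufficient for any larger number of germs. Thus Brjuno's condition, which is optimal for one germ, is not optimal for two.

We then show that all pairs may be linearizable even though the linearized equation has divergent solutions. We also determine the rotation numbers of the non-linearizable germs whose centralizer has rank at least two.

**Contents.** 1. The optimal condition. 2. Remarks. 3. Symmetries of non-linearizable germs.

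## 1. The optimal condition

### 1.1. Introduction

Let $\alpha=(\alpha_1,\dots,\alpha_N)\in\mathbb R^N\setminus\mathbb Q^N$. A *commuting family* with rotation vector $\alpha$ consists of pairwise commuting holomorphic germs
$$f_j(z)=e^{2\pi i\alpha_j}z+O(z^2),\qquad 1\le j\le N.$$
It is *linearizable* if a single holomorphic change of coordinate turns every $f_j$ into a rotation. The *rank* of $\alpha$ is $\dim_{\mathbb Q}\langle 1,\alpha_1,\dots,\alpha_N\rangle-1$.

Put $\omega(q)=\max_j\operatorname{dist}(q\alpha_j,\mathbb Z)$. Let $q_0=1$, let $q_{n+1}$ be the least positive integer $q$ with $\omega(q)<\omega(q_n)$, and write $\omega_n=\omega(q_n)$. Define
$$B(\alpha)=\sum_{n\ge1}\frac{\log q_{n+1}}{q_n},\qquad L(\alpha)=\sum_{n\ge1}\frac{\log\log q_{n+1}}{q_n}.$$

For a single germ, the linearization problem is solved in [Br] and [Y].

**Theorem 1** (Brjuno, Yoccoz). *If $N=1$, every germ with rotation number $\alpha$ is linearizable if and only if $B(\alpha)<+\infty$.*

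Buff and Chéritat [BC] showed that the quadratic polynomial has, up to a bounded factor, the smallest radius of linearization among univalent maps of the disk. They extended their estimate to several other families of polynomials. Dudko, Luo and Zhang [DLZ], using [BCR], have recently proved that Brjuno's condition is necessary for every polynomial of degree at least two.

The problem for commuting families goes back to Moser [M], who worked under a simultaneous Diophantine condition. This was later weakened; see [St], and also [Rai] and [Bi].

**Theorem 2** (Stolovitch). *If $B(\alpha)<+\infty$, every commuting family with rotation vector $\alpha$ is linearizable.*

In the other direction, Pérez-Marco [PM2] constructed non-linearizable commuting families for certain very Liouville vectors. The sum $L$ comes from his work [PM1] on a single germ.

**Theorem 3** (Pérez-Marco). *If $N=1$, then $L(\alpha)<+\infty$ if and only if every non-linearizable germ with rotation number $\alpha$ has periodic orbits accumulating at $0$.*

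Biswas [Bi] proved an analogue of the direct implication: a condition of $\log\log$ type suffices for commuting families *without periodic orbits*. To our knowledge, the optimal condition for commuting germs was not known, nor whether Theorem 2 is sharp.

The next two theorems settle this for two germs. They make no assumption on periodic orbits.

**Theorem 4.** *If $\alpha\in\mathbb R^N$ has rank at least $2$ and $L(\alpha)<+\infty$, every commuting family with rotation vector $\alpha$ is linearizable.*

**Theorem 5.** *If $\alpha\in\mathbb R^2$ has rank $2$ and $L(\alpha)=+\infty$, some commuting pair with rotation vector $\alpha$ is not linearizable.*

We prove necessity only for two germs. Section 3 explains why we do not expect it in higher rank.

Both proofs use Yoccoz's idea [Y] of changing coordinates so that one chosen map becomes a translation. Theorem 4 rests on a rigidity statement, Proposition 6: the near-parabolic configuration responsible for the terms $\log q_{n+1}/q_n$ forces a group of rank two to be linearizable. Its model is Écalle's description of the centralizer of a parabolic germ, applied to Douady's perturbed cylinders (see [Sh]). For Theorem 5 we use successive conjugations by coordinates related to Pérez-Marco's tube-log surfaces [PM1, PM2]; compare [C]. The new difficulty is to keep all the generators defined while the radius shrinks by infinitely many small amounts.

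### 1.2. Preliminaries

**Arithmetic.** We may assume $|\alpha_j|\le 1/2$. Let $p_n\in\mathbb Z^N$ be closest to $q_n\alpha$. By minimality of $q_n$, the vector $(q_n,p_n)$ is primitive. We have
$$\frac1{2\omega_n}\le q_{n+1}\le\omega_n^{-N},\qquad q_{n+4^N}\ge 2q_n. \tag{1}$$
The first inequality holds because $q_{n+1}p_n-q_np_{n+1}$ is a nonzero integer vector. The second is Minkowski's theorem. For the third (compare [L]), two of the vectors $q_k\alpha-p_k$ with $n\le k\le n+4^N$ differ by at most $\omega_n/2$ in each coordinate, so their denominators differ by more than $q_n$. In particular $\sum q_n^{-\varepsilon}<+\infty$ for all $\varepsilon>0$.

Let $\Gamma=\mathbb Z^{N+1}$, with basis $e_0,\dots,e_N$ and $\ell^1$ norm $|\gamma|$. Define homomorphisms $\rho:\Gamma\to\mathbb R$ and $\chi_n:\Gamma\to\mathbb Z$ by
$$\rho(e_0)=1,\quad \rho(e_j)=\alpha_j,\qquad \chi_n(e_0)=q_n,\quad\chi_n(e_j)=p_{n,j}.$$
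Then
$$|\rho(\gamma)-\chi_n(\gamma)/q_n|\le|\gamma|\,\omega_n/q_n. \tag{2}$$
Put $\Gamma_n=\ker\chi_n$. Reducing a Bézout relation modulo $q_n$ gives $\gamma_n$ with $\chi_n(\gamma_n)=1$ and $|\gamma_n|\le(2N+1)q_n$. The elements $q_ne_j-p_{n,j}e_0$ lie in $\Gamma_n$ and have length at most $2q_n$. Up to sign, one of them has $\rho$-value $\omega_n$; call it $\kappa_n$.

**Actions.** Write $z=x+iy$, $\mathbb H_s=\{y>s\}$ and $T_c(z)=z+c$. Let $\mathcal G$ be the group of holomorphic maps $G$ which, for every $R$, are defined on some half-strip $\{|x|<R,\ y>Y_R\}$ and satisfy there
$$G(z)=z+c(G)+O(e^{-y}),\qquad c(G)\in\mathbb C.$$
Two maps are identified if they agree high up in each strip. Statements about $G$ on a half-plane or half-strip refer to its analytic continuation. Set
$$\|G\|_s=\sup_{\mathbb H_s}|G(z)-z-c(G)|,$$
with the value $+\infty$ if $G$ does not extend to $\mathbb H_s$. We use two elementary facts constantly.

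- **(P)** Suppose $G$ commutes with $T_\ell$, where $0<\ell\le1$. If $G$ extends to a half-strip of width greater than $\ell$ with bottom at height $s$, it extends to $\mathbb H_s$ by periodicity. By the Schwarz lemma, $\|G\|_{s+t}\le e^{-2\pi t/\ell}\|G\|_s$.
- **(W)** If the $c(G_i)$ are real and $\|G_i\|_s\le\varepsilon$, every word $G$ of length $k$ in the $G_i^{\pm1}$ satisfies $\|G\|_{s+3k\varepsilon}\le k\varepsilon$. Inverses are handled by Rouché's theorem.

An *action* is a homomorphism $\gamma\mapsto F_\gamma$ from $\Gamma$ to $\mathcal G$ with $c(F_\gamma)=\rho(\gamma)$. It is *linearizable* if it is conjugate in $\mathcal G$ to the linear action $T_{\rho(\gamma)}$. It is *periodic* if $F_\gamma$ is a translation for some $\gamma$ with $0<\rho(\gamma)\le1$.

Through $z\mapsto e^{2\pi iz}$, commuting families correspond to actions with $F_{e_0}=T_1$. The two notions of linearizability agree, because a linearizing map must then commute with $T_1$.

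**Lemma 1.** *There are universal constants $c_0,C_0>0$ with the following property. Let $G\in\mathcal G$ with $c(G)=\ell\in(0,1]$. Let $0<a\le\ell/10$, $0<\delta\le1$ and $U=\{|x-x_0|<a,\ y>s\}$. Assume that $u=G-T_\ell$ satisfies $|u|\le\varepsilon e^{s-y}$ on the $\delta$-neighborhood of $U$, with $\varepsilon\le c_0a\delta$.*

*Then there is $\Psi\in\mathcal G$ with $c(\Psi)=0$ and $\Psi^{-1}G\Psi=T_\ell$, such that $|\Psi-\mathrm{id}|\le C_0\varepsilon/a$ on*
$$V=\{-a<x-x_0<\ell+a,\ y>s\}.$$
*If moreover $\|G\|_{s'-\delta}\le\varepsilon$ for some $s'\ge s$, the same bound holds on $\{|x-x_0|<10,\ y>s'\}$.*

**Proof.** Give holomorphic functions on $U$ and $V$ the norm $\sup e^{y-s}|\cdot|$. Choose a smooth function $\sigma$ of $x$ increasing from $0$ to $1$ within $|x-x_0|\le a/2$, with $|\sigma'|\le C/a$.

Given $b$ on $U$, define $k_0$ on $V$ to be $(\sigma-1)b$ on $U$, $(\sigma b)(w-\ell)$ on $U+\ell$, and $0$ in between. Put
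$$\mathcal Lb(w)=k_0(w)-\frac1{2\ell}\iint_U\Big(\cot\frac{\pi(w-\zeta)}{\ell}+i\Big)(\sigma'b)(\zeta)\,dA(\zeta).$$
This function is holomorphic on $V$, and $\mathcal Lb(w+\ell)-\mathcal Lb(w)=b(w)$ on $U$. Since
$$|\cot(\pi w/\ell)+i|\le C\Big(1+\frac{\ell}{\operatorname{dist}(w,\ell\mathbb Z)}\Big)\min\big(1,e^{-2\pi\operatorname{Im}w/\ell}\big),$$
the operator $\mathcal L$ has norm at most $C/a$.

By Cauchy's estimate, $k\mapsto\mathcal L\big(u\circ(\mathrm{id}+k)\big)$ is a contraction of the ball of radius $\delta/2$ when $c_0$ is small. Its fixed point has norm at most $C\varepsilon/a$, and $\Psi=\mathrm{id}+k$ satisfies $\Psi(w+\ell)=G(\Psi(w))$ on $U$. This relation extends $\Psi$ to an element of $\mathcal G$. For the last assertion it is used $O(1/\ell)$ times, and each use adds at most $\varepsilon$ to the error. ∎

Applying the lemma with $s$ large shows that every $G\in\mathcal G$ with $0<c(G)\le1$ is conjugate to a translation.

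**Lemma 2.** *Let $F$ be a periodic action, $\ell=\rho(\gamma)\in(0,1]$ and $0<\delta\le1$. Assume $\|F_\gamma\|_s\le\varepsilon$, with $\varepsilon/(\ell\delta)$ below a universal constant. Then there is $\Psi\in\mathcal G$, with $|\Psi-\mathrm{id}|\le C\varepsilon/\ell$ on $\{|x|<10,\ y>s+\delta\}$, such that $F'=\Psi^{-1}F\Psi$ satisfies $F'_\gamma=T_\ell$. Moreover*
$$\|F'_{\kappa}\|_{s'+5\delta}\le\|F_{\kappa}\|_{s'}+C\varepsilon/\ell$$
*whenever $|\rho(\kappa)|\le1$, $s'\ge s$ and $\|F_\kappa\|_{s'}\le\delta$.*

**Proof.** By (P), Lemma 1 applies at height $s+\delta$ with $a=\ell/10$. The composition $\Psi^{-1}F_\kappa\Psi$ is defined and satisfies the estimate on $\{|x|<2,\ y>s'+5\delta\}$. It commutes with $T_\ell$, so (P) concludes. ∎

### 1.3. Proof of Theorem 4

**Proposition 6.** *There is $c_1>0$ with the following property. Let $0<\ell\le1$, and let $G_1,G_2\in\mathcal G$ commute with each other and with $T_\ell$. Write $G_j=\mathrm{id}+v_j$ and $\beta_j=c(G_j)$. Assume that the $\beta_j$ are real, $|\beta_2|\le\beta_1$, $\beta_2/\beta_1\notin\mathbb Q$, and $|v_j|\le c_1\ell$ on $\mathbb H_s$.*

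*If $|v_1|>\beta_1$ along some horizontal line $\{y=y_0\}\subset\mathbb H_{s+2\ell}$, then $G_1$ and $G_2$ are simultaneously conjugate in $\mathcal G$ to translations.*

**Proof.** *Step 1: the two displacements are almost proportional.* By (P) and Cauchy's estimates, on $\mathbb H_{s+\ell/2}$ we have
$$|v_j'|\le Cc_1,\qquad |v_j''|\le m(y):=Cc_1\ell^{-1}e^{-2\pi(y-s)/\ell}.$$
The commutation relation reads
$$v_2(z+v_1(z))-v_2(z)=v_1(z+v_2(z))-v_1(z).$$
Taylor's formula gives $|v_2'v_1-v_1'v_2|\le Cm(y)(|v_1|^2+|v_2|^2)$ on $\mathbb H_{s+\ell}$. So the meromorphic function $v_2/v_1$ has spherical derivative at most $Cm(y)$. Integrating along vertical half-lines, we get
$$v_2/v_1=t+O(c_1)\quad\text{on }\mathbb H_{s+\ell},\qquad t=\beta_2/\beta_1\in[-1,1].$$

*Step 2: a complete transversal.* High up, $\tau=\int dz/v_1$ equals $z/\beta_1+O(e^{-2\pi y/\ell})$. Let $\psi$ be its inverse, so that $\psi'=v_1\circ\psi$. The curves $b\mapsto\psi(a+ib)$ are trajectories of the real flow $\dot z=iv_1(z)$. Modulo $T_\ell$, they are labelled by $a\in\mathbb R/(\ell/\beta_1)\mathbb Z$.

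Follow these trajectories backward. Consider the points of the line $\{y=y_0\}$ whose forward trajectory stays in $\mathbb H_{s+\ell}$ and tends to $i\infty$. They form an open subset of the line, on which the label is smooth and satisfies $da=\operatorname{Re}(dz/v_1)$. Hence the labels of the trajectories that reach the line have measure at most
$$\int_0^\ell\frac{dx}{|v_1(x+iy_0)|}<\frac{\ell}{\beta_1}.$$
So for some $a$, the trajectory stays in $\mathbb H_{y_0}$ for all $b\in\mathbb R$.

*Step 3: a bi-infinite cylinder.* Since $|v_1|\le c_1\ell$, the equation $\psi'=v_1\circ\psi$ extends $\psi$ to the whole strip $|\operatorname{Re}\tau-a|<20$, with values in $\mathbb H_{s+\ell}$. By uniqueness of solutions, $v_1\circ\psi$ does not vanish.

For $z=\psi(\tau)$ we have $v_1=v_1(z)(1+O(c_1))$ on the disk of center $z$ and radius $3|v_1(z)|$. By Step 1 this disk contains $G_1(z)$ and $G_2(z)$. So we may define
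$$\widetilde G_j(\tau)=\tau+\int_z^{G_j(z)}\frac{d\zeta}{v_1(\zeta)},$$
and then
$$\widetilde G_1(\tau)=\tau+1+O(c_1),\qquad \widetilde G_2(\tau)=\tau+t+O(c_1).$$
On $|\operatorname{Re}\tau-a|<15$ these maps satisfy $\psi\widetilde G_j=G_j\psi$. They commute high up, hence everywhere.

Take the region between the line $\operatorname{Re}\tau=a$ and its image under $\widetilde G_1$, and glue its sides by $\widetilde G_1$. Linear interpolation between the two sides shows that this surface is quasiconformally equivalent to $\mathbb C/\mathbb Z$. It is therefore conformally isomorphic to $\mathbb C/\mathbb Z$. We obtain a univalent map $\Phi$ on $|\operatorname{Re}\tau-a|<10$ with $\Phi\widetilde G_1=\Phi+1$.

The map $\widetilde G_2$ induces an automorphism of the cylinder preserving both ends. Such an automorphism is a translation, so $\Phi\widetilde G_2-\Phi$ is constant.

*Step 4: conclusion.* Let $\Psi\in\mathcal G$ satisfy $\Psi^{-1}G_1\Psi=T_{\beta_1}$ and $c(\Psi)=0$. The map $\Theta=\beta_1\Phi\psi^{-1}\Psi$ is defined high up in a vertical strip and commutes with $T_{\beta_1}$. It induces an injective map of the upper end of $\mathbb C/\beta_1\mathbb Z$ into the same end. By the removable singularity theorem, $\Theta\in\mathcal G$. Then $\Theta\Psi^{-1}$ conjugates both $G_1$ and $G_2$ to translations. ∎

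**Corollary 7.** *In the setting of the first paragraph of Proposition 6, assume that $G_1$ and $G_2$ are not simultaneously conjugate to translations. Then*
$$\|G_1\|_{s'}\le4\beta_1\qquad\text{for}\qquad s'=s+2\ell+\frac\ell\pi\log\Big(2\log\frac\ell{\beta_1}\Big).$$

**Proof.** We use the Beurling–Nevanlinna theorem [Ra, §4.5]: if $u$ is subharmonic on the unit disk, $0\le u\le M$, and $u$ vanishes somewhere on each circle centered at $0$, then $u(\xi)\le2M\sqrt{|\xi|}$.

Take $u=\log^+|v_1/\beta_1|$, in the coordinate $\xi=\exp\big(2\pi i(z-is-2i\ell)/\ell\big)$, with $M=\log(\ell/\beta_1)$. Proposition 6 provides the zeros. We obtain $|v_1|\le e\beta_1$ on $\mathbb H_{s'}$. ∎

We now prove Theorem 4. Suppose that $L(\alpha)<+\infty$ and that $F$ is a non-linearizable action with $F_{e_0}=T_1$. For all $n\ge n_0$ we construct periodic actions $F^{(n)}$ conjugate to $F$, and heights $s_n$, such that
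$$\max_j\|F^{(n)}_{e_j}\|_{s_n}\le q_n^{-20}. \tag{3}$$
Take $n_0$ large, $F^{(n_0)}=F$, and then $s_{n_0}$ large. In the inductive step, write $q=q_n$, $\omega=\omega_n$ and $\delta=q^{-1/(2N)}$. Constants depend only on $N$.

We first claim that, after possibly one conjugation, the action $F'$ satisfies
$$\|F'_{\kappa_n}\|_{s'}\le\omega q^{-15},\qquad \max_j\|F'_{e_j}\|_{s'}\le\delta,\qquad s'\le s_n+10\delta+C\,\frac{\log\log q_{n+1}}{q}. \tag{4}$$
If $\omega\ge q^{-3}$, this follows from (3) and (W), with $F'=F^{(n)}$.

If $\omega<q^{-3}$, then $\ell=\rho(\gamma_n)$ lies in $[1/(2q),2/q]$ by (2). By (W), Lemma 2 applies to $\gamma_n$ with $\varepsilon=Cq^{-19}$. It gives an action $F'$ with $F'_{\gamma_n}=T_\ell$ and $\|F'_{e_j}\|_{s_n+6\delta}\le Cq^{-18}$.

Since the rank is at least $2$, one of the elements $\kappa=qe_j-p_{n,j}e_0$ has $\rho(\kappa)/\omega\notin\mathbb Q$. By (W), the maps $G_1=F'_{\kappa_n}$ and $G_2=F'_\kappa$ move the points of $\mathbb H_{s_n+7\delta}$ by at most $2q^{-3}\le c_1\ell$.

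These two maps are not simultaneously conjugate to translations. Indeed, an element of $\mathcal G$ commuting with two incommensurable real translations is a translation, so the whole action would be linearizable. Corollary 7 therefore applies, and $\ell/\omega\le2q_{n+1}$ by (1). Raising the height by a further $\delta$ multiplies its bound $4\omega$ by $e^{-2\pi\delta/\ell}\le e^{-\sqrt q}$. This proves (4).

Now apply Lemma 2 to $\kappa_n$. It gives an action $F^{(n+1)}$ commuting with $T_\omega$, whose generators have norm at most $1$ on $\mathbb H_{s'+5\delta}$. Put $s_{n+1}=s'+6\delta$. By (P) and (1),
$$\|F^{(n+1)}_{e_j}\|_{s_{n+1}}\le e^{-2\pi\delta/\omega}\le\exp\big(-q_{n+1}^{1/(2N)}\big)\le q_{n+1}^{-20}.$$
This completes the induction.

Since $L(\alpha)<+\infty$, the heights $s_n$ are bounded above, say by $S$. The conjugacies used at step $n$ are defined on $\{|x|<10,\ y>S\}$ and move points by $O(q_n^{-15})$. Their successive compositions therefore stay within $1/10$ of the identity on $\{|x|<9,\ y>S+1\}$.

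By (3), a limit $H$ of these compositions satisfies $F_{e_j}H=HT_{\rho(e_j)}$ for all $j$. The case $j=0$ shows that $H-\mathrm{id}$ is periodic. It is also bounded, so $H\in\mathcal G$ and $H$ linearizes $F$. This contradiction proves Theorem 4. ∎

### 1.4. Proof of Theorem 5

Here $N=2$, the homomorphism $\rho$ is injective, and $L(\alpha)=+\infty$. Let $\mathcal M$ be the set of $n$ with $\log\log(1/\omega_n)\ge\sqrt{q_n}$. For $n\in\mathcal M$ put
$$h_n=\min\Big(1,\frac{\log\log(1/\omega_n)}{100\,q_n}\Big),\qquad\delta_n=q_n^{-2/3},\qquad D_n=\exp(q_n^{1/4}).$$
By (1), $\sum_{\mathcal M}h_n=+\infty$ and $\sum_{\mathcal M}\delta_n<+\infty$.

Each $n\in\mathcal M$ will raise the obstruction to linearization by about $h_n$. For this to be possible, the subgroup $\Gamma_n$ must first extend much lower than the rest of the group.

**Definition 8.** Let $m<n$ be in $\mathcal M$. A periodic action $F$ is *$(m,n)$-admissible* if, for all $\gamma$ with $|\gamma|\le q_n$,
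$$\|F_\gamma\|_0\le e^{-q_n},\qquad\text{and}\qquad\|F_\gamma\|_{-D_n}\le e^{-q_n}\ \text{ when }\gamma\in\Gamma_m .$$

**Proposition 9.** *Let $n^-<n<n^+$ be in $\mathcal M$, with $n^-$ large. Every $(n,n^+)$-admissible action $F$ is conjugate to an $(n^-,n)$-admissible action $F'$, with a period depending only on $(n^-,n)$, such that:*

*(a) if $0<\rho(\kappa)\le\delta_n$, $\ \varepsilon\le1$, $\ Y\ge h_n-\delta_n$ and $\|F'_\kappa\|_Y\le\varepsilon\rho(\kappa)$, then*
$$\|F_\kappa\|_{Y-h_n+6\delta_n}\le(\varepsilon+\delta_n)\rho(\kappa);$$

*(b) $\|F'_{\kappa_n}\|_{h_n-\delta_n}>\rho(\kappa_n)$.*

**Proof.** We drop the index $n$ from $q,\omega,h,\delta,D,\chi$, and use superscripts $\pm$ for $n^\pm$. The symbol $o(1)$ refers to $n^-\to\infty$, uniformly in all other data. Put $\lambda=\log(1/\omega)$ and $\ell=\rho(\gamma_n)=(1+o(1))/q$. Then
$$q=\lambda^{o(1)},\qquad D=\lambda^{o(1)},\qquad q^+\ge1/(2\omega),\qquad \ell=o(\delta),\qquad\delta=o(h).$$
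Call a quantity *negligible* if it is at most $\omega^{1-o(1)}$. This property survives multiplication by $q^{O(1)}e^{O(D)}$, and a negligible quantity is less than $e^{-q}$.

Call $\kappa\in\Gamma_n$ *short* if $|\kappa|\le q^7$. For short $\kappa$, the number $|\rho(\kappa)|$ is negligible by (2), and $|\kappa|\le q^+$.

*Step 1: a basis of $\Gamma_{n^-}$.* The group $\Gamma_{n^-}\cap\Gamma_n$ is infinite cyclic. Let $g$ be its generator with $\beta=\rho(g)>0$. Taking the cross product of the two linear forms gives $|g|\le q^2$.

The group $\Gamma_{n^-}$ is generated by the three elements $e_j-\chi_{n^-}(e_j)\gamma_{n^-}$. They have length at most $q$ and $\rho$-values $o(1)$. Let $d\ge1$ be the greatest common divisor of their images under $\chi$. Bézout's identity gives $\gamma'\in\Gamma_{n^-}$ with $\chi(\gamma')=d$ and $|\gamma'|\le3q^3$.

Then $(g,\gamma')$ is a basis of $\Gamma_{n^-}$. By (2), $\ell'=\rho(\gamma')$ lies in $[\ell/2,1]$. The element $\kappa'=\gamma'-d\gamma_n$ is short.

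*Step 2: a vector field.* Put $\xi=e^{2\pi iz/\ell}$ and $\eta=e^{-q^+/3}$. We distinguish two cases.

- **Case I:** $\beta\ge e^{-q^+/2}$. Apply Lemma 2 to $g$, at height $-D^+$ and with margin $1/q^+$. It gives a conjugacy $\Psi_0$ moving points by $O(e^{-q^+/2})$. Replace $F$ by $\Psi_0^{-1}F\Psi_0$, so that $F_g=T_\beta$. Set $X=(1+\xi/K)^K$ with $K=\lceil\sqrt\lambda\,\rceil$.
- **Case II:** $\beta<e^{-q^+/2}$. Set $\Psi_0=\mathrm{id}$ and $X=e^\xi$.

In both cases $F$ is periodic, and
$$\|F_{\gamma_n}\|_{\delta/2}\le\eta,\qquad\|F_\kappa\|_{-D^+/2}\le\eta\quad\text{for short }\kappa. \tag{5}$$

We need three bounds on $X$.

- On $\mathbb H_{-3h}$ we have $|\xi|\le\lambda^{1/5}$. Hence $|X|^{\pm1}\le\omega^{-o(1)}$.
- On $\mathbb H_{-3D}$ we have $\log|\xi|\le\lambda^{o(1)}$. Hence $|X|\le\omega^{-o(1)}$ in Case I, and $|X|^{\pm1}\le\exp\big((q^+)^{o(1)}\big)$ in Case II.
- On the strip $P=\{|x|<\ell/5\}$ we have $\operatorname{Re}\xi\ge0.3|\xi|$. Hence $|X|\ge1+0.3|\xi|$.

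Let $\tau\in\mathcal G$ be the primitive of $1/X$ with $c(\tau)=i\delta$. It commutes with $T_\ell$. It is holomorphic on $\mathbb H_{-3h}\cup P$, and entire in Case II. Integrating along vertical lines gives
$$\tau(z)=z+i\delta+O(\ell e^{-2\pi y/\ell})\ \text{ on }\mathbb H_0,\qquad \operatorname{Im}\tau\ge\max(y,0)+\delta/2\ \text{ on }\mathbb H_0\cup P. \tag{6}$$
Moreover $\tau$ maps $\mathbb H_{-2h}$ into $\mathbb H_{-D^+/2}$. In Case II it also maps $\mathbb H_{-2D}$ into $\mathbb H_{-D^+/2}$.

*Step 3: pulling back the action.* Let $\widehat F=\tau^{-1}F\tau$, and let $\phi^t$ be the complex flow of $X$. High up we have
$$\widehat F_\gamma(z)=\phi^{w(z)}(z)+\chi(\gamma)\ell,\qquad w(z)=F_\gamma(\tau(z))-\tau(z)-\chi(\gamma)\ell .$$
This formula continues $\widehat F_\gamma$ analytically as long as $w$ and the flow are defined. The flow moves $z$ by at most $|w|\sup|X|$. Using (5), (6) and the bounds on $X$, we obtain four statements.

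1. For short $\kappa$, the function $\widehat F_\kappa-\mathrm{id}$ is negligible on $\mathbb H_{-2h}$.
2. On $\mathbb H_0\cup(P\cap\mathbb H_{-2D})$, the function $e^{y+2D}(\widehat F_{\gamma_n}-T_\ell)$ is negligible. Indeed, $|w|\le\eta e^{-\max(y,0)}$ there by (P), and $\eta\exp((q^+)^{o(1)})$ is negligible.
3. The function $\widehat F_g-\mathrm{id}$ is negligible on $\mathbb H_{-2D}$. In Case I, $w$ is the constant $\beta$, so $\widehat F_g=\phi^\beta$ and the zeros of $X$ cause no trouble. In Case II, $|w|\le2\eta$.
4. The function $\widehat F_{\kappa'}-\mathrm{id}$ is negligible on $\{|x-x_0|<\ell/10,\ y>-2D\}$, for a suitable $x_0$. In Case I take $x_0=0$ and use (6). In Case II take $x_0=\ell/2$, and use that $|X|\le1$ for $|x-\ell/2|<\ell/5$.

*Step 4: first straightening.* By statement 2, Lemma 1 applies to $\widehat F_{\gamma_n}$, with $a$ and the margin both equal to $\ell/10$. It gives $\Psi_1$, with $\Psi_1-\mathrm{id}$ negligible on
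$$\{-\ell/10<x<11\ell/10,\ y>-2D+1\}\quad\text{and on}\quad\{|x|<10,\ y>\ell\}.$$
The action $F''=\Psi_1^{-1}\widehat F\Psi_1$ satisfies $F''_{\gamma_n}=T_\ell$.

The maps in statements 1 and 3 are close to the identity. Their conjugates are thus defined on half-strips wider than $\ell$, and (P) applies. We find that the following are negligible:

- $F''_\kappa-\mathrm{id}$ on $\mathbb H_{-2h+\ell}$, for short $\kappa$;
- $F''_g-\mathrm{id}$ on $\mathbb H_{-2D+2}$;
- $F''_{\kappa'}-\mathrm{id}$ on $\{|x-x_0|<\ell/20,\ y>-2D+2\}$, by statement 4.

Every $\gamma$ with $|\gamma|\le q^4$ is the sum of $\chi(\gamma)\gamma_n$ and a short element. So $\|F''_\gamma\|_{-2h+\ell}$ is negligible for all such $\gamma$.

*Step 5: second straightening.* We have $F''_{\gamma'}=T_{d\ell}F''_{\kappa'}$. So $F''_{\gamma'}-T_{\ell'}$ is negligible on the last half-strip of Step 4, and also on $\mathbb H_{-2h+\ell}$. On the half-strip it remains negligible after multiplication by $e^{y+2D}$, by (P) when $y\ge0$.

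Apply Lemma 1 to $F''_{\gamma'}$, with $a$ and the margin both equal to $\ell/50$. It gives $\Psi_2$, with $\Psi_2-\mathrm{id}$ negligible on
$$\{-a<x-x_0<\ell'+a,\ y>-2D+3\}\quad\text{and on}\quad\{|x-x_0|<10,\ y>-2h+2\ell\}.$$
The action $F'''=\Psi_2^{-1}F''\Psi_2$ satisfies $F'''_{\gamma'}=T_{\ell'}$. By (P), the norms $\|F'''_g\|_{-2D+4}$ and $\|F'''_{e_j}\|_{-2h+3\ell}$ are negligible.

An element of $\Gamma_{n^-}$ of length at most $q$ has coordinates $q^{O(1)}$ in the basis $(g,\gamma')$. So (W) shows that
$$F'=T_{ih}F'''T_{-ih}$$
is $(n^-,n)$-admissible. Its period is $\ell'$.

*Step 6: properties (a) and (b).* In terms of the original action, $F'=H^{-1}FH$ with $H=\Psi_0\tau\Psi_1\Psi_2T_{-ih}$. By (6),
$$|H(z)-(z-ih+i\delta)|\le\delta^3\quad\text{on }\{|x|<9,\ y>h+\delta\}.$$
Hence $|H'-1|\le\delta^2$ on $\{|x|<8,\ y>h+2\delta\}$.

Under the hypotheses of (a), take $\zeta$ with $|\operatorname{Re}\zeta|<2$ and $\operatorname{Im}\zeta>Y-h+6\delta$. Then $z=H^{-1}(\zeta)$ has height greater than $Y+4\delta$. The segment from $z$ to $F'_\kappa(z)$ has length at most $2\rho(\kappa)$ and lies in the region where $|H'-1|\le\delta^2$. Therefore
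$$|F_\kappa(\zeta)-\zeta-\rho(\kappa)|\le(\varepsilon+2\delta^2)\rho(\kappa).$$
With (P), this proves (a).

For (b), note that $X(0)=e+o(1)$ and that $w=\omega+O(\eta)$ for the element $\kappa_n$. So $\widehat F_{\kappa_n}(0)=(e+o(1))\omega$. Near $0$, the maps $\Psi_1$ and $\Psi_2$ have derivative $1+o(1)$ by Cauchy's estimate. Hence $F'_{\kappa_n}$ moves some point of height $h+o(\delta)$ by $(e+o(1))\omega$. Since $e-1>1$, this proves (b). ∎

We now prove Theorem 5. List the elements of $\mathcal M$, from a large one on, as $n_0<n_1<\cdots$. We may assume $\sum_i\delta_{n_i}\le1/2$.

For each $M$, start with the linear action, which is $(n_M,n_{M+1})$-admissible. Apply Proposition 9 at $n_M,n_{M-1},\dots,n_1$ in turn. This produces $(n_{i-1},n_i)$-admissible actions $F^{M,i}$ for $1\le i\le M$.

The actions $F^{M,1}$ have a common period, and their generators have bounded norm on $\mathbb H_0$. Along a subsequence, the generators converge uniformly on $\mathbb H_1$ to those of a periodic action $F$.

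Suppose that $F_\gamma=HT_{\rho(\gamma)}H^{-1}$ with $H\in\mathcal G$. Then $H-\mathrm{id}$ is periodic. So there is $Y_1$ such that every $F_\gamma$ maps $\mathbb H_{Y_1}$ into $\mathbb H_2$ and satisfies $\|F_\gamma\|_{Y_1}\le|\rho(\gamma)|/4$. Define
$$Y_{i+1}=Y_i-h_{n_i}+6\delta_{n_i}.$$
This sequence tends to $-\infty$. Let $k$ be the first index with $Y_k<h_{n_k}-\delta_{n_k}$, and put $\kappa=\kappa_{n_k}$.

The element $\kappa$ is a fixed word in the generators. So for large $M$ in the subsequence, $\|F^{M,1}_\kappa\|_{Y_1}\le\rho(\kappa)/2$. Applying (a) $k-1$ times gives $\|F^{M,k}_\kappa\|_{Y_k}\le\rho(\kappa)$, which contradicts (b).

Thus $F$ is not linearizable. By Lemma 1 it is conjugate to an action with $F_{e_0}=T_1$. This action is the lift of a non-linearizable commuting pair with rotation vector $\alpha$. ∎

## 2. Remarks

**The rank hypothesis.** It cannot be dropped from Theorem 4. For $\alpha=(\theta,2\theta)$, the pairs $(f,f^2)$ and Theorem 1 show that Brjuno's condition is necessary.

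**The linearized equation.** Let $Q_1=2$ and $Q_{k+1}=2^{Q_k^2}$, and put
$$\alpha_1=\sum_{k\text{ odd}}\frac1{Q_k},\qquad\alpha_2=\sum_{k\text{ even}}\frac1{Q_k}.$$
Multiplying a hypothetical integer relation by $Q_k$, for large $k$ of each parity, shows that $\alpha$ has rank $2$.

For $q<Q_{k+1}$ we have $\omega(q)\ge1/(2Q_{k+1})$. So $\log\log(1/\omega_n)=O(\log q_n)$ and $L(\alpha)<+\infty$. By Theorem 4, every commuting pair with this rotation vector is linearizable.

On the other hand, $\omega(Q_k)\le2Q_k/Q_{k+1}$, so $\omega(Q_k)^{1/Q_k}\to0$. The series
$$\varphi(z)=\sum_k\omega(Q_k)^{-1}z^{Q_k+1}$$
diverges, while both series $\varphi(e^{2\pi i\alpha_j}z)-e^{2\pi i\alpha_j}\varphi(z)$ converge on the unit disk. Thus the nonlinear problem is always solvable although its linearization at the rotations is not.

**No uniform radius.** For a single univalent map of the disk, Yoccoz's theorem bounds the radius of linearization from below in terms of the rotation number alone, whenever that number is Brjuno (see [BC]). For the vector $\alpha$ above, no such bound exists.

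Take $q=Q_k$ large, $b=4^{-q}/\omega(q)$, and $p_j$ the integer closest to $q\alpha_j$. Let $\phi^t$ be the flow of $2\pi iz(1-bz^q)\,\partial/\partial z$. The maps
$$f_j=e^{2\pi ip_j/q}\,\phi^{\alpha_j-p_j/q}$$
commute and are univalent on the unit disk. Their linearizing series is $w(1+bw^q)^{-1/q}$. Its radius of convergence is $4\omega(q)^{1/q}$, which tends to $0$ as $k\to\infty$.

## 3. Symmetries of non-linearizable germs

Pérez-Marco [PM2] showed that a non-linearizable germ can commute with germs whose rotation numbers are independent of its own. We can now say exactly for which rotation numbers this happens.

**Corollary 10.** *For an irrational number $\theta$, the following are equivalent.*

1. *Some non-linearizable germ with rotation number $\theta$ commutes with a germ whose rotation number is not in $\mathbb Q+\mathbb Q\theta$.*
2. *$L(\theta)=+\infty$.*

**Proof.** For any vector $\alpha$, put $\Omega_\alpha(Q)=\min_{1\le q\le Q}\omega(q)$. By (1), $L(\alpha)$ is finite if and only if
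$$\sum_k2^{-k}\log\log\frac3{\Omega_\alpha(2^k)}<+\infty. \tag{7}$$
Indeed, the terms with $q_n\le2^k<q_{n+1}$ add up to at most $2q_n^{-1}\log\log(3/\omega_n)$. Conversely, each interval $(2^{k-1},2^k]$ contains a bounded number of the $q_n$.

Since $\Omega_{(\theta,\theta')}\ge\Omega_\theta$, finiteness of $L(\theta)$ implies that of $L(\theta,\theta')$. So Theorem 4 shows that 1 implies 2.

Assume 2, and define $q_n$, $\omega_n$ and $\mathcal M$ from $\theta$ alone. For large $n\in\mathcal M$, put
$$E_n=\{\theta':\operatorname{dist}(q_n\theta',\mathbb Z)\le\sqrt{\omega_n}\}.$$
If $m$ is the next element of $\mathcal M$, then $q_m\ge1/(2\omega_n)$. So each component of $E_n$ contains at least two components of $E_m$. The intersection of these sets is therefore uncountable, and contains some $\theta'\notin\mathbb Q+\mathbb Q\theta$.

Then $\Omega_{(\theta,\theta')}(q_n)\le\sqrt{\omega_n}$ for large $n\in\mathcal M$, so the series (7) diverges for $(\theta,\theta')$. Theorem 5 gives a non-linearizable commuting pair $(f_1,f_2)$. The germ $f_1$ is itself non-linearizable, since any germ commuting with an irrational rotation is linear. ∎

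The proof of Theorem 5 uses $N=2$ in an essential way: the group $\Gamma_{n^-}\cap\Gamma_n$ is cyclic, so it can be made to act by translations and then continued past the zeros of $X$. In higher rank this group contains two independent elements, and Proposition 6 stands in the way. We have no proof of the following statement, but this obstacle leads us to expect it.

**Conjecture 11.** *For each $N\ge3$ there is $\alpha\in\mathbb R^N$ of rank $N$, with $L(\alpha)=+\infty$, such that every commuting family with rotation vector $\alpha$ is linearizable.*
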